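\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\fS{{\mathfrak S}}
\def\bj{{\mathbf j}}
\def\bu{{\mathbf u}}
\def\sHom{{\mathcal H}om}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Romanoff's theorem for polynomials]{An asymptotic formula in the polynomial analogue of Romanoff's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11T06, 11T55, 14F20}

\begin{abstract}
Let $g\in\F_q[x]$ have degree $\delta\ge1$. The proportion of monic polynomials of degree $n$ that are the sum of a monic irreducible polynomial of degree $n$ and a power of $g$ is known to be of order $1/\delta$ for $n\ge\delta$. We show that it is asymptotic to $1-(1-1/n)^{\lceil n/\delta\rceil}$ as $q\to\infty$, uniformly in $n\ge3$ and $g$. For a fixed large $q$, we confine its limit points as $n\to\infty$ to a short interval containing the density predicted by the Poisson model.
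\end{abstract}
\maketitle

\section{Introduction}

Romanoff~\cite{Romanoff} proved that the integers $p+2^l$, with $p$ prime, have positive lower density. It is not known whether their density exists. A probabilistic model of Bombieri (see~\cite{DDDR,Romani}) suggests a value near $0.437$, whereas Elsholtz and Schlage-Puchta~\cite{ES} have proved the lower bound $0.107648$.

More is known about patterns of primes in $\F_q[x]$. Bary-Soroker~\cite{BS} and, in even characteristic, Carmon~\cite{Carmon} count prime tuples of fixed degree as $q\to\infty$. Sawin and Shusterman~\cite{SS} count prime pairs of growing degree over suitable fixed fields, and Gou, Wang and Xu~\cite{GWX} do so for every odd $q>10^{200}$, uniformly in the shift.

Let $g\in\F_q[x]$ have degree $\delta\ge1$. Denote by $r(n,g,q)$ the proportion of monic $f\in\F_q[x]$ of degree $n$ such that $f=h+g^l$ for some monic irreducible $h$ of degree $n$ and some integer $l\ge0$. Shparlinski and Weingartner~\cite{SW} proved that
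\begin{equation}\label{eq:SW}
\frac{1+\delta/n}{\delta}\ge r(n,g,q)>
\frac{(1-2q^{-n/2})^2(1+\delta/n)^{-1}}
{\delta+\frac{8q}{q-1}\left(1+e^\gamma\min\left\{5\sqrt{\delta/q},\frac{\log6\delta}{\log q}\right\}\right)},
\end{equation}
where $\gamma$ is Euler's constant. Multiple representations and related sumsets have since been studied by Wang~\cite{Wang}. Even as $n,q\to\infty$, the bounds~\eqref{eq:SW} only place $r(n,g,q)$ between $1/(\delta+8)$ and $1/\delta$. We close this gap. Throughout, implied constants are absolute and
$$
m=m(q)=\left\lfloor\sqrt{\log q}\,/\,24\right\rfloor .
$$

\begin{theorem}\label{thm1}
For all $q$, all $n\ge3$ and all $g\in\F_q[x]$ of degree $\delta\ge1$,
$$
r(n,g,q)=\left(1-\left(1-\frac1n\right)^{\lceil n/\delta\rceil}\right)\left(1+O\left(\frac1{m!}\right)\right).
$$
\end{theorem}

In particular, for $n\ge\max\{3,\delta\}$ we have
$$
r(n,g,q)=\left(1-e^{-1/\delta}\right)\left(1+O\left(\frac\delta n+\frac1{m!}\right)\right).
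$$
No relation between $n$ and $q$ is assumed, and the characteristic is arbitrary. For linear $g$, the interval $[1/9,1]$ given by~\eqref{eq:SW} is thus replaced by the limit $1-1/e$. The proof also shows that, for fixed $\delta$, the number of representations of $f$ tends in distribution to the Poisson law of mean $1/\delta$ as $n,q\to\infty$.

When $q$ is fixed, congruences have to be taken into account. We write $P$ for a monic irreducible polynomial, and put
$$
|f|=q^{\deg f},\qquad \Theta(f)=\prod_{P\mid f}\left(1-\frac1{|P|}\right)^{-1},\qquad Q_z=\prod_{\deg P\le z}P .
$$
For a residue class $f$ modulo $Q_z$, let $w_z(f)$ be $\Theta(Q_z)$ times the density of the integers $l\ge0$ with $\gcd(f-g^l,Q_z)=1$. The analogue of Bombieri's prediction is
$$
\rho(g)=\lim_{z\to\infty}\frac1{|Q_z|}\sum_{f\bmod Q_z}\left(1-e^{-w_z(f)/\delta}\right).
$$
Since $w_z(f)$ is the mean of $w_{z+1}$ over the lifts of $f$, Jensen's inequality shows that this sequence is non-increasing, so the limit exists.

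\begin{theorem}\label{thm2}
Suppose that $m\ge2$. For $1\le k\le m$, the limit
$$
M_k=\lim_{z\to\infty}\frac1{|Q_z|}\sum_{f\bmod Q_z}w_z(f)^k
$$
exists, with $M_1=1$ and $M_k=1+O(\delta^{1/4}q^{-1/16})$. The number $\rho(g)$, and every limit point of $r(n,g,q)$ as $n\to\infty$, lie between the last two partial sums of
$$
\sum_{k=1}^m\frac{(-1)^{k-1}M_k}{k!\,\delta^k}.
$$
Consequently,
$$
\limsup_{n\to\infty}|r(n,g,q)-\rho(g)|\ll\frac{1}{m!\,\delta^{m-1/4}}.
$$
\end{theorem}

For example, if $m\ge3$, then every limit point has the form
\begin{equation}\label{eq:second}
\frac1\delta-\frac{M_2}{2\delta^2}+O\left(\delta^{-11/4}\right),\qquad\text{where } M_2\ge\Theta(g).
\end{equation}
For $g=Q_z$ we have $\Theta(g)\ge\log\delta/\log q$. So the relative error $O(\delta^{-1}\log2\delta)$ in~\cite[(1.2)]{SW} is of the right order for such $q$.

We expect that $r(n,g,q)\to\rho(g)$ for every fixed $q$ and $g$. We do not prove this for any $q$, and our results add nothing to~\eqref{eq:SW} when $q$ is small. The reason is that we can count prime $k$-tuples only when $q\ge2^{800k^2}$, so a given field provides only finitely many moments.

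The proof of~\eqref{eq:SW} uses two moments of the number of representations, the second being bounded by a sieve. We evaluate $m$ moments, in the manner of Gallagher~\cite{Gallagher}. This requires a count of prime tuples that is uniform in the field, the degree and the shifts (Proposition~\ref{prop:tuples}), which we derive from a vanishing theorem in \'etale cohomology. The general plan of combining such vanishing with Betti number bounds follows~\cite{GWX,Sawin,SS}, and vanishing cycles are used for this purpose in~\cite{Sawin,SS}. Here we restrict to cells at infinity on which the polynomials have many prescribed double roots, and show that each of these roots removes one degree of cohomology. To average the singular series we use the argument of Murty, Rosen and Silverman~\cite{MRS}, as adapted in~\cite{SW}.

Finally, let $\widetilde r(n,g,q)$ be the corresponding proportion among all polynomials of degree $n$, where neither $f$ nor $h$ has to be monic.

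\begin{theorem}\label{thm3}
Theorem~\ref{thm2} holds for $\widetilde r(n,g,q)$. So does Theorem~\ref{thm1}, with an additional term $O(1/n)$ when $\delta\mid n$.
\end{theorem}

\section{The cohomological estimate}

\subsection{Notation and standard facts}
Let $\cM_e$ be the affine space of monic polynomials of degree $e$. It is open in the projective space $\cD_e$ of effective divisors of degree $e$ on $\mathbb P^1$. Fix an odd prime $\ell\nmid q$. The sign character of the symmetric group defines a local system of rank one on the reduced divisors, and we let $\cS_e$ be its extension by zero to $\cD_e$. Its trace function on $\cM_e(\F_q)$ is $(-1)^e\mu$, where $\mu$ is the M\"obius function.

Let $\cK_{e,j}$ be the direct image of the pullback of $\cS_j$ under the finite addition map $\cD_j\times\cD_{e-j}\to\cD_e$, and let $\cK_e=\bigoplus_{j=0}^e\cK_{e,j}$. We write $\cS(a)$ and $\cK(a)$ for the pullbacks of $\cS_e$ and $\cK_e$ by a family $a$ of polynomials of degree $e$. These sheaves are lisse where $a$ is squarefree. A divisor of a product of coprime polynomials splits uniquely, so
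\begin{equation}\label{eq:fact}
\cS(ab)\cong\cS(a)\otimes\cS(b),\qquad \cK(ab)\cong\cK(a)\otimes\cK(b)
\end{equation}
where $a$ and $b$ are coprime.

All these sheaves are defined over $\mathbb Z_\ell$ and have free stalks. Until Section~\ref{sec:sums} we reduce them modulo $\ell$, work over $\kappa=\overline\F_q$, and ignore Tate twists. We use three standard facts.

\smallskip
(A) If a complex lies in ${}^pD^{\ge0}$ for the perverse $t$-structure, then its restriction to a subvariety locally defined by $c$ equations lies in ${}^pD^{\ge-c}$. On an affine variety, a complex in ${}^pD^{\ge0}$ has $H^i_c=0$ for $i<0$. See~\cite[4.1.2 and 4.1.10]{BBD}.

\smallskip
(B) Let $\eta$ be the generic point of the strict localization of $\A^1$ at $0$. Given $\lambda\colon Z\to\A^1$ and a closed point $y$ with $\lambda(y)=0$, the Milnor fibre is $Z_{(y)}\times_{\A^1_{(0)}}\bar\eta$, where $Z_{(y)}$ is the strict localization. For a bounded constructible complex $\cG$ on $Z_\eta$, let $\Psi_y(\cG)$ be its cohomology complex on the Milnor fibre, that is, the stalk of the nearby cycles. This is unchanged by smooth pullback. On a fibre product over $\A^1$ it satisfies Gabber's K\"unneth formula~\cite[Th\'eor\`eme~4.7]{Illusie}:
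$$
\Psi_{(y_1,y_2)}(\cG_1\boxtimes\cG_2)\cong\Psi_{y_1}(\cG_1)\otimes\Psi_{y_2}(\cG_2).
$$

(C) For a family of polynomials $G$, the scheme of monic divisors $E$ of $G$ of a given degree is \'etale over the base wherever $E$ is coprime to $G/E$. This is Hensel's lemma: the Jacobian of $G\bmod E$ with respect to $E$ is multiplication by $-G/E$ modulo $E$.

\subsection{Double roots}

\begin{lemma}\label{lem:sqf}
Let $L$ be a field, $\xi\in L$ and $h,w\in L[x]$, with $h(\xi)\ne0$. Suppose that $\phi=w+h/(x-\xi)^2$ has non-zero derivative. If $\alpha$ is transcendental over $L$, then $(x-\xi)^2(w+\alpha)+h$ has no multiple root.
\end{lemma}

\begin{proof}
A multiple root $x_0$ differs from $\xi$ and satisfies $\phi'(x_0)=0$. Hence $x_0$ and $\alpha=-\phi(x_0)$ are algebraic over $L$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:hom}
Let $\cF$ be a constructible sheaf on a variety $V$, and let $T$ be an irreducible scheme that is a limit of \'etale $V$-schemes. Suppose that, on an \'etale neighbourhood of the image of some geometric point of $T$, the sheaf $\cF$ is the tensor product of a lisse sheaf and $\cS(E)$, where $E$ is a smooth map to $\cM_2$ whose value at that point is a square. Then $\Hom(\cF|_T,\F_\ell)=0$.
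\end{lemma}

\begin{proof}
The sheaf $\sHom(\cS_2,\F_\ell)$ is the direct image of the sign local system from the squarefree locus. As $\A^2$ is normal, it is the anti-invariant part of the direct image of $\F_\ell$ under the double cover $\A^2\to\cM_2$. A square has only one preimage, so the stalk there is zero.

The formation of $\sHom$ commutes with smooth pullback. Hence any homomorphism $\cF|_T\to\F_\ell$ vanishes near the given point, and so at the generic point of $T$. It therefore takes each local section to a locally constant function which is generically zero, and thus zero.
\end{proof}

\subsection{Vanishing of cohomology}

\begin{proposition}\label{prop:van}
Let $n\ge3$, $2\le k\le n$ and $n/k<j\le n$. Let $h_2,\dots,h_k$ be non-zero polynomials of degree less than $n$. On the space $X=\cM_j\times\cM_{n-j}$ of pairs $(a,b)$, put
$$
\cF=\cS(a)\otimes\bigotimes_{i=2}^k\cK(ab+h_i).
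$$
Then $H_c^{2n-i}(X,\cF)=0$ for $0\le i\le n/(10k)$.
\end{proposition}

\begin{proof}
Put $d=\lfloor n/(10k)\rfloor$ and $\cG=R\sHom(\cF,\F_\ell)$. By Poincar\'e duality, we must show that $H^i(X,\cG)=0$ for $i\le d$.

Suppose first that $d=0$. Choose $\xi\in\kappa$ which is not a root of any $h_i$, and let $w$ be the generic monic polynomial of degree $n-2$. The function $w+h_i/(x-\xi)^2$ has non-zero derivative. For $n\ge4$ this is because the linear coefficient of $w$ is a free variable, and for $n=3$ it is because the function has a simple pole at infinity. By Lemma~\ref{lem:sqf}, each $(x-\xi)^2w+h_i$ is squarefree. As $j\ge2$, there is a geometric point of $X$ with $ab=(x-\xi)^2w$ and $(x-\xi)^2\mid a$. By (C) and~\eqref{eq:fact}, Lemma~\ref{lem:hom} applies at this point with $T=X$, and gives $H^0(X,\cG)=0$.

From now on let $d\ge1$, so that
\begin{equation}\label{eq:room}
j\ge5d+3\qquad\text{and}\qquad n\ge k(6d+3)+1.
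\end{equation}

\emph{Step 1: reduction to stalks at infinity.}
Let $\iota$ be the inclusion of $X$ in $\overline X=\cD_j\times\cD_{n-j}$, and put $\cQ=R\iota_*\cG$. Then $H^i(X,\cG)=H^i(\overline X,\cQ)$. The complex $\cQ[n]$ is the Verdier dual of $\iota_!\cF[n]\in{}^pD^{\le0}$, so it lies in ${}^pD^{\ge0}$.

Choose distinct $x_1,\dots,x_{2d+1}\in\kappa$, none of them a root of any $h_i$. Choose points $\xi_1,\dots,\xi_j$ and $\zeta_1,\dots,\zeta_{n-j}$ of $\mathbb P^1(\kappa)$ such that the first list begins with
\begin{equation}\label{eq:list}
\infty,\ x_1,\ x_1,\ x_2,\ x_2,\ \dots,\ x_{2d+1},\ x_{2d+1},
\end{equation}
and there are no other repetitions within or between the lists. The divisors containing $\xi_1+\dots+\xi_{j-s}$ form a linear subspace $\Pi_s$ of $\cD_j$ of dimension $s$. Define $\Pi'_t\subseteq\cD_{n-j}$ in the same way from the $\zeta_i$, and let $\Pi_{-1}$ and $\Pi'_{-1}$ be empty. Then $\overline X$ is stratified by the cells
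$$
C_{s,t}=(\Pi_s\setminus\Pi_{s-1})\times(\Pi'_t\setminus\Pi'_{t-1})\cong\A^{s+t}.
$$
Each is locally defined by $n-s-t$ equations, so (A) gives $H^i_c(C_{s,t},\cQ)=0$ for $i<s+t$. This disposes of the cells with $s+t>d$. It now suffices to prove that the stalk $\cQ_y$ is concentrated in degrees at least $d+1$ whenever $y$ is a closed point of a cell with $s+t\le d$.

Fix such a point $y=(a^0,b^0)$. The divisor $a^0+b^0$ is the sum of a fixed part, taken from the two lists, and a moving part of degree at most $d$. By~\eqref{eq:room}, the fixed part of $a^0$ contains all of~\eqref{eq:list}. At least $d+1$ of the $x_i$ avoid the moving part, say $x_1,\dots,x_{d+1}$. Each of them has multiplicity $2$ in $a^0$ and $0$ in $b^0$.

Choose $c\in\kappa$ outside the support of $a^0+b^0$, and pass to the coordinate $z=1/(x-c)$. Points of $\overline X$ near $y$ are now pairs $(a,b)$ of monic polynomials in $z$. Put
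$$
F=ab,\qquad\lambda=F(0),\qquad H_1=0,\qquad H_i=z^nh_i(c+1/z)\quad(2\le i\le k).
$$
Near $y$, the open set $X$ is given by $\lambda\ne0$, and on it
$$
\cF=\cS(a)\otimes\bigotimes_{i=2}^k\cK(F+\lambda H_i).
$$
We have $\lambda(y)=0$, and $\cQ_y=R\Gamma(\operatorname{Gal}(\bar\eta/\eta),\Psi_y(\cG))$. So it is enough to prove that
\begin{equation}\label{eq:goal}
\Psi_y(\cG)\ \text{is concentrated in degrees at least } d+1.
\end{equation}

\emph{Step 2: a local product decomposition.}
Write the value of $F$ at $y$ as $F^0=E_0^0E_1^0\cdots E_{d+1}^0R^0$, with pairwise coprime monic factors chosen as follows. For $\nu\ge1$ we take $E_\nu^0=(z-z_\nu)^2$, where $z_\nu=1/(x_\nu-c)$. The factor $E_0^0$ is the part of $F^0$ supported at $z=0$ and at the remaining multiple roots. Thus $R^0$ is squarefree.

Put $e_\nu=\deg E_\nu^0$ and $e=\sum_\nu e_\nu$. The list~\eqref{eq:list} contributes $4d+3$ to $e$, the moving part contributes at most $d$, and the other fixed points met by the moving part contribute at most $d$. Hence $e\le6d+3$, and $ke+1\le n$ by~\eqref{eq:room}.

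By (C), on an \'etale neighbourhood $W$ of $y$ there are monic divisors $E_{\nu,i}$ of $F+\lambda H_i$, for $0\le\nu\le d+1$ and $1\le i\le k$, which take the value $E_\nu^0$ at $y$. There are also factorizations into monic polynomials
$$
a=A\,E_{1,1}\cdots E_{d+1,1}\,R_a,\qquad b=B\,R_b,\qquad E_{0,1}=AB.
$$
We introduce one variety over the $\lambda$-line for each $\nu$.
\begin{itemize}
\item For $\nu\ge1$, let $Z_\nu$ parametrize the tuples $(\lambda,\Phi,E_1,\dots,E_k)$, where $\Phi$ is a polynomial of degree less than $2k$, and $E_i$ is a monic quadratic divisor of $\Phi+\lambda H_i$.
\item Let $Z_0$ parametrize the tuples $(\lambda,\Phi,A,B,E_2,\dots,E_k)$, where $\deg\Phi\le ke_0$ and $\Phi(0)=\lambda$. Here $A$ and $B$ are monic of the same degrees as above, $E_1=AB$, and each $E_i$ is a monic divisor of $\Phi+\lambda H_i$ of degree $e_0$.
\end{itemize}
Put $N_0=z\prod_iE_{0,i}$ and $N_\nu=\prod_iE_{\nu,i}$ for $\nu\ge1$. Taking $E_i=E_{\nu,i}$ and $\Phi=F\bmod N_\nu$ defines maps $W\to Z_\nu$, and hence a map
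$$
\pi\colon W\longrightarrow Z=Z_0\times_{\A^1}Z_1\times_{\A^1}\dots\times_{\A^1}Z_{d+1}.
$$

This map is smooth at $y$, of relative dimension $n-ke-1$. Indeed, the $N_\nu$ are pairwise coprime near $y$. By the Chinese remainder theorem, a point of $Z$ near $\pi(y)$ prescribes $F$ modulo the monic polynomial $\prod_\nu N_\nu$ of degree $ke+1\le n$. Every monic $F$ of degree $n$ in this class satisfies $F(0)=\lambda$ and all the divisibility conditions, and these $F$ are parametrized by $\cM_{n-ke-1}$. The only remaining datum is the factorization of $F/\prod_\nu E_{\nu,1}$ as $R_aR_b$, and this is an \'etale choice by (C).

Let $y_\nu$ be the image of $y$ in $Z_\nu$. As $k\ge2$, at $y_\nu$ we have $\Phi\equiv F^0\bmod(E_\nu^0)^2$, so $\Phi/E_\nu^0$ is coprime to $E_\nu^0$. By (C), for $\nu\ge1$ the variety $Z_\nu$ is \'etale at $y_\nu$ over the affine space of pairs $(\lambda,\Phi)$. Near $y_0$, the variety $Z_0$ is quasi-finite over the space of its polynomials $\Phi$. After shrinking, the fibres of $Z_\nu\to\A^1$ therefore have dimension at most $ke_\nu$, and for $\nu\ge1$ this map is smooth of relative dimension $ke_\nu$.

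Define sheaves on $Z_0$ and on $Z_\nu$, $\nu\ge1$, by
$$
\cF_0=\cS(A)\otimes\bigotimes_{i=2}^k\cK(E_i),\qquad
\cF_\nu=\cS(E_1)\otimes\bigotimes_{i=2}^k\cK(E_i).
$$
The cofactors $R_a$ and $(F+\lambda H_i)/\prod_\nu E_{\nu,i}$ are squarefree near $y$. The sheaves attached to them are lisse there, and become constant on a smaller \'etale neighbourhood. By~\eqref{eq:fact}, the sheaf $\cF$ is then a direct sum of copies of $\pi^*(\boxtimes_\nu\cF_\nu)$.

Let $\mathbb D$ denote Verdier duality on the generic fibres over the $\lambda$-line, and put $\cG_\nu=\mathbb D(\cF_\nu)[-2ke_\nu]$. By the bound on dimensions, $\cG_\nu$ is concentrated in degrees at least $0$. On $W_\eta$, which is smooth of dimension $n-1$, we have $\cG=\mathbb D(\cF)[-2(n-1)]$. Since $\pi$ is smooth of relative dimension $n-1-ke$, this is a direct sum of copies of $\pi^*(\boxtimes_\nu\cG_\nu)$. By (B), it follows that $\Psi_y(\cG)$ is a direct sum of copies of
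$$
\bigotimes_{\nu=0}^{d+1}\Psi_{y_\nu}(\cG_\nu).
$$
Every factor is concentrated in degrees at least $0$. So~\eqref{eq:goal} follows once we show that $H^0(\Psi_{y_\nu}(\cG_\nu))=0$ for $1\le\nu\le d+1$.

\emph{Step 3: a single double root.}
Let $\nu\ge1$, and let $T$ be the Milnor fibre of $Z_\nu$ at $y_\nu$. By smoothness, $\cG_\nu=R\sHom(\cF_\nu,\F_\ell)$, so the group in question is $\Hom(\cF_\nu|_T,\F_\ell)$. Also by smoothness, $T$ is a limit of generic fibres of regular local schemes, and so it is irreducible.

By (C), $Z_\nu$ is \'etale at $y_\nu$ over the space of triples $(\lambda,\Phi,E_1)$ with $E_1\mid\Phi$, which is a vector bundle over $\A^1\times\cM_2$. Hence $E_1$ is a smooth map on the fibres of $\lambda$. Moreover, the locus $E_1=(z-z_\nu)^2$ is \'etale at $y_\nu$ over the affine space of pairs $(\lambda,w)$, where
$$
\Phi=(z-z_\nu)^2w,\qquad \deg w\le2k-3.
$$
Lift the generic point of the strict localization of this locus to a geometric point of $T$. There $\lambda$ and the coefficients of $w$, including the constant and linear ones, are algebraically independent. Since $H_i(z_\nu)\ne0$ for $i\ge2$, Lemma~\ref{lem:sqf} shows that $\Phi+\lambda H_i$, and hence $E_i$, is squarefree at this point. Thus $\cK(E_2),\dots,\cK(E_k)$ are lisse there, and Lemma~\ref{lem:hom} gives $\Hom(\cF_\nu|_T,\F_\ell)=0$.
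\end{proof}

\subsection{Sums of the M\"obius function}\label{sec:sums}
Let $h_1,\dots,h_k\in\F_q[x]$ be distinct, of degree less than $n$. For $\bj=(j_1,\dots,j_k)$, put $|\bj|=j_1+\dots+j_k$ and
$$
S(\bj)=\sum_{f\in\cM_n(\F_q)}\ \prod_{i=1}^k\ \sum_{\substack{a_i\in\cM_{j_i}(\F_q)\\a_i\mid f+h_i}}\mu(a_i).
$$

\begin{lemma}\label{lem:S}
If $n\ge3$, $2\le k\le n$, $1\le j_i\le n$ and $|\bj|>n$, then
$$
|S(\bj)|\le3\cdot2^{16kn}q^{n-n/(20k)}.
$$
\end{lemma}

\begin{proof}
Let $Y$ be the variety of tuples $(f,a_1,b_1,\dots,a_k,b_k)$ of monic polynomials with $\deg f=n$, $\deg a_i=j_i$ and $a_ib_i=f+h_i$. Put $\cS_Y=\bigotimes_i\cS(a_i)$. Up to sign, $S(\bj)$ is the sum of the trace function of $\cS_Y$ over $Y(\F_q)$.

We may assume that $j_1>n/k$. The map from $Y$ to the space $X$ of pairs $(a_1,b_1)$ is finite. The direct image of $\cS_Y$ is a direct summand of the sheaf of Proposition~\ref{prop:van}, formed with the shifts $h_i-h_1$. Hence $H_c^{2n-i}(Y_\kappa,\cS_Y)=0$ for $i\le n/(10k)$ with coefficients in $\F_\ell$. By Nakayama's lemma the same is true over $\mathbb Z_\ell$, and so over $\overline{\mathbb Q}_\ell$. The trace formula and Deligne's bound~\cite[3.3.1]{Deligne} now give
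$$
|S(\bj)|\le q^{n-n/(20k)}\sum_i\dim H^i_c(Y_\kappa,\cS_Y).
$$

To bound the Betti numbers we write $\mu$ as a Ramanujan sum. Over $\cM_j$, consider the scheme of units $u$ modulo $a$, given by
\begin{equation}\label{eq:units}
uv=1+aw,\qquad\deg u,\deg v<j,\quad\deg w<j-1.
\end{equation}
Let $\tau(u)$ be the coefficient of $x^{j-1}$ in $u$, and let $\cL_\psi$ be a non-trivial Artin--Schreier sheaf. We claim that the direct image with compact support of $\cL_\psi(\tau)$ on $\cM_j$ is geometrically isomorphic to $\cS_j[-j]$.

If $a$ has a multiple root $\xi$, then the translations $u\mapsto u+ta/(x-\xi)$ preserve the units and add $t$ to $\tau(u)$. So the fibre over $a$ has no cohomology. Over the ordered configurations of distinct roots $\xi_1,\dots,\xi_j$, the functions $u(\xi_i)/a'(\xi_i)$ identify the fibres with $\mathbb G_m^j$, compatibly with permutations, and their sum is $\tau(u)$. The cohomology $H^*_c(\mathbb G_m,\cL_\psi)$ is a line in degree one. Its $j$-th tensor power is therefore a line in degree $j$, on which permutations act by their sign. This proves the claim.

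Adjoin to $Y$ the variables and equations~\eqref{eq:units} for every $a_i$. We obtain a closed subscheme of $\A^N$ defined by $N'$ equations of degree at most $2$, where $N\le5kn$ and $N'\le3kn$. By the claim, its cohomology with compact support and coefficients in $\cL_\psi(\sum_i\tau(u_i))$ is a shift of $H^*_c(Y_\kappa,\cS_Y)$. For any such subscheme and any linear phase, Katz~\cite[Theorem~12]{Katz} bounds the sum of the Betti numbers by $3\cdot4^{N+N'}$. This is at most $3\cdot2^{16kn}$.
\end{proof}

\section{Auxiliary results}

\subsection{Simultaneous irreducibility of several shifts}
For polynomials $h_1,\dots,h_k$, let $\omega_P$ be the number of residue classes that they occupy modulo $P$, and put
$$
\fS(h_1,\dots,h_k)=\prod_P\sigma_P,\qquad
\sigma_P=\left(1-\frac{\omega_P}{|P|}\right)\left(1-\frac1{|P|}\right)^{-k}.
$$
Recall that the number $I_q(n)$ of monic irreducible polynomials of degree $n$ satisfies
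\begin{equation}\label{eq:PNT}
q^n-2q^{n/2}\le nI_q(n)\le q^n.
\end{equation}

\begin{proposition}\label{prop:tuples}
Let $n\ge3$, $1\le k\le n$ and $q\ge2^{800k^2}$. Let $h_1,\dots,h_k\in\F_q[x]$ be distinct, of degree less than $n$. The number of monic $f$ of degree $n$ for which all the $f+h_i$ are irreducible is
$$
\frac{q^n}{n^k}\left(\fS(h_1,\dots,h_k)+O\left(q^{-n/(40k)}\right)\right).
$$
\end{proposition}

\begin{proof}
By~\eqref{eq:PNT} we may assume that $k\ge2$. The von Mangoldt function satisfies $\Lambda(f)=-\sum_{a\mid f}\mu(a)\deg a$, so
\begin{equation}\label{eq:expand}
\sum_{f\in\cM_n(\F_q)}\prod_{i=1}^k\Lambda(f+h_i)=(-1)^k\sum_{1\le j_1,\dots,j_k\le n}j_1\cdots j_k\,S(\bj).
\end{equation}
By~\eqref{eq:PNT}, proper prime powers contribute at most $2kn^{k-1}q^{n/2}\ll q^{3n/4}$ to the left side. By Lemma~\ref{lem:S}, the terms with $|\bj|>n$ contribute at most
$$
3n^{2k}2^{16kn}q^{n-n/(20k)}\le2^{19kn}q^{n-n/(20k)}\le q^{n-n/(40k)}
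$$
to the right side.

If $|\bj|\le n$, then squarefree $a_1,\dots,a_k$ either impose inconsistent conditions on $f$, or restrict $f$ to one class modulo their least common multiple, which has degree at most $n$. Hence $S(\bj)=q^nc(\bj)$, where
$$
\sum_{j_1,\dots,j_k\ge0}c(\bj)u_1^{j_1}\cdots u_k^{j_k}
=\prod_P\Bigl(1+\frac1{|P|}\sum_I\prod_{i\in I}\bigl(-u_i^{\deg P}\bigr)\Bigr).
$$
Here $I$ runs over the non-empty subsets of $\{1,\dots,k\}$ on which the $h_i$ are congruent modulo $P$. Since $\prod_P(1-u^{\deg P}/|P|)=1-u$, the product equals $H(\bu)\prod_i(1-u_i)$, where $H$ is obtained by dividing the factor at $P$ by $\prod_i(1-u_i^{\deg P}/|P|)$. At $\bu=(1,\dots,1)$, the factor of $H$ at $P$ is $\sigma_P$.

For $|u_i|\le q^{1/(4k)}$, the factor of $H$ at $P$ is $1+O(k^2|P|^{-7/4})$, with a further term $O(2^k|P|^{-3/4})$ if $P$ divides some difference $h_i-h_{i'}$ with $i\ne i'$. There are at most $k^2n$ such $P$. So these errors sum to $O(2^kk^2nq^{-3/4})=O(nq^{-1/2})$, and $H$ is holomorphic on this polydisc with
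$$
H(\bu)-1\ll2^nq^{-1/2}.
$$
If $|\bj|>n\ge k$, then $c(\bj)$ is a signed sum of at most $2^k$ coefficients of $H-1$, each of total degree at least $|\bj|-k$. By Cauchy's estimate, $c(\bj)\ll4^nq^{-|\bj|/(4k)}$. Therefore
$$
\sum_{|\bj|>n}j_1\cdots j_k|c(\bj)|\ll4^nq^{-n/(8k)}\Bigl(\sum_{j\ge1}jq^{-j/(8k)}\Bigr)^k\ll q^{-n/(16k)}.
$$
Finally, differentiating $H(\bu)\prod_i(1-u_i)$ once in each variable gives
$$
(-1)^k\sum_{\bj}j_1\cdots j_k\,c(\bj)=H(1,\dots,1)=\fS(h_1,\dots,h_k).
$$
Inserting these estimates in~\eqref{eq:expand} completes the proof.
\end{proof}

\subsection{Averages of some products}
In this subsection we assume that $m\ge2$. For $D$ coprime to $g$, we write $\ord_D(g)$ for the order of $g$ modulo $D$.

\begin{lemma}\label{lem:theta}
Let $1\le A\le m^2$ and $K\ge2$. The mean of $\Theta(g^{l'}-g^l)^A$ over $0\le l<l'<K$ is $1+O(\delta^{1/4}q^{-1/16})$. Moreover, the series $\sum_{P\nmid g}1/(|P|\ord_P(g))$ converges.
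\end{lemma}

\begin{proof}
We first show that, for $f\ne0$ and $N\ge\max\{1,\deg f\}$,
\begin{equation}\label{eq:point}
\Theta(f)^A\le1+O\left(N^{1/4}q^{-1/16}\right).
\end{equation}
We have $\log\Theta(f)\le2\sum_{P\mid f}1/|P|$ and $A\le(\log q)/576$. If $N\le q^{1/2}$, then $A\log\Theta(f)\le2Aq^{-1/2}\ll q^{-1/16}$, which suffices. If $N=q^t$ with $t>1/2$, then~\eqref{eq:PNT} gives
$$
\sum_{P\mid f}\frac1{|P|}\le\sum_{1\le i\le t}\frac1i+\frac N{q^t}\le3t.
$$
Hence $\Theta(f)^A\le N^{1/96}\le N^{1/4}q^{-1/16}$, and~\eqref{eq:point} follows.

Write $\Theta(f)^A=\sum_{D\mid f}\beta(D)$, where $D$ runs over monic squarefree polynomials and $\beta$ is multiplicative, with $\beta(P)=(1-1/|P|)^{-A}-1\ge1/|P|$. There are $K-s$ pairs with $l'-l=s$, and this number decreases with $s$. So for $D$ coprime to $g$,
\begin{equation}\label{eq:prop}
\text{the proportion of pairs with } D\mid g^{l'}-g^l\text{ is at most }1/\ord_D(g).
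\end{equation}
The mean in question is therefore at least $1$ and at most
\begin{align*}
\Theta(g)^A\sum_{\gcd(D,g)=1}\frac{\beta(D)}{\ord_D(g)}
&=\sum_{t\ge1}\frac{\Theta(g)^A}{t(t+1)}\sum_{\ord_D(g)\le t}\beta(D)\\
&\le\sum_{t\ge1}\frac1{t(t+1)}\,\Theta\Bigl(g\prod_{s\le t}(g^s-1)\Bigr)^A.
\end{align*}
The last polynomial has degree at most $2\delta t^2$. Both assertions now follow from~\eqref{eq:point}.
\end{proof}

For $K\ge k$, let $\overline\fS_k(K)$ be the mean of $\fS(g^{l_1},\dots,g^{l_k})$ over $0\le l_1<\dots<l_k<K$. Note that $\overline\fS_1(K)=1$.

\begin{lemma}\label{lem:sing}
For $2\le k\le m$ and $K\ge k$ we have
$$
\overline\fS_k(K)=1+O\left(\delta^{1/4}q^{-1/16}\right).
$$
Moreover, the limit $M_k$ exists, and $\overline\fS_k(K)\to M_k$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Let $t_P$ be the number of pairs $i<i'$ with $P\mid g^{l_{i'}}-g^{l_i}$. Then $k-t_P\le\omega_P\le k$, so Bernoulli's inequality gives
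\begin{equation}\label{eq:sigma}
1-\frac{k^2}{|P|^2}\le\sigma_P\le\left(1-\frac1{|P|}\right)^{-t_P}.
\end{equation}
Hence
$$
1-\frac{2k^2}q\le\fS\le U,\qquad\text{where}\quad U=\prod_{i<i'}\Theta(g^{l_{i'}}-g^{l_i}).
$$
Apply the inequality of the arithmetic and geometric means, and then Lemma~\ref{lem:theta} with $A=\binom k2$ and $A=2\binom k2$. We find that $U$ and $U^2$ both have mean $1+O(\delta^{1/4}q^{-1/16})$. This proves the first assertion.

Let $\fS_z$ and $U_z$ be the parts of $\fS$ and $U$ that come from the $P$ of degree at most $z$. By~\eqref{eq:sigma},
$$
-k^2q^{-z}U\le\fS-\fS_z\le U(1-U_z/U).
$$
We have $(1-U_z/U)^2\le\log(U/U_z)$. For $z\ge\delta$, by~\eqref{eq:prop}, this logarithm has mean at most
$$
k^2\sum_{\deg P>z}\frac1{|P|\ord_P(g)}.
$$
By Lemma~\ref{lem:theta} and the Cauchy--Schwarz inequality, the mean of $|\fS-\fS_z|$ thus tends to $0$ as $z\to\infty$, uniformly in $K$.

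By the Chinese remainder theorem, $\fS_z$ is $\Theta(Q_z)^k$ times the proportion of classes $f\bmod Q_z$ for which all the $f-g^{l_i}$ are coprime to $Q_z$. For fixed $z$ this is bounded, so tuples with repeated exponents are negligible as $K\to\infty$. Hence the mean of $\fS_z$ tends to $|Q_z|^{-1}\sum_fw_z(f)^k$. The uniformity in $K$ allows us to interchange the two limits, which proves the second assertion.
\end{proof}

\section{The asymptotic formulas}

\subsection{Monic polynomials}
Put $K=\lceil n/\delta\rceil\le n$. If $f=h+g^l$ with $f$ and $h$ monic of degree $n$, then $0\le l<K$. Let $C(f)$ be the number of $l$ in this range for which $f-g^l$ is irreducible. We compare the binomial moments of $C(f)$ with those of $K$ independent trials of probability $1/n$. These are, respectively,
$$
B_k=\frac1{q^n}\sum_{f\in\cM_n(\F_q)}\binom{C(f)}k\qquad\text{and}\qquad b_k=\binom Kk\frac1{n^k}.
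$$
Both vanish for $k>K$. Since $800\log2<24^2$, Proposition~\ref{prop:tuples} applies whenever $1\le k\le\min\{m,K\}$, and gives
\begin{equation}\label{eq:B}
B_k=b_k\left(\overline\fS_k(K)+O\left(q^{-n/(40k)}\right)\right).
\end{equation}
By the Bonferroni inequalities, $r(n,g,q)$ lies between any two consecutive partial sums of $\sum_{k\ge1}(-1)^{k-1}B_k$. The same is true of
$$
r_0=1-(1-1/n)^K
$$
and $\sum_{k\ge1}(-1)^{k-1}b_k$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Put $\theta=K/n\le1$. Then $b_k\le\theta^k/k!$ and $r_0\ge1-e^{-\theta}\ge\theta/2$. As $r(n,g,q)\le\theta$ by~\eqref{eq:PNT}, the theorem holds if $m\le1$.

Let $m\ge2$. If $K\ge2$, then $\delta<n$, and so $\theta\le2/\delta$. By~\eqref{eq:B} and Lemma~\ref{lem:sing},
$$
\sum_{k=1}^m|B_k-b_k|\ll\theta q^{-1/40}+\delta^{1/4}q^{-1/16}\sum_{2\le k\le K}\frac{\theta^k}{k!}\ll\theta q^{-1/40}.
$$
Truncating both alternating sums at $k=m$, we obtain
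$$
r(n,g,q)-r_0\ll\sum_{k=1}^m|B_k-b_k|+b_m\ll\theta\left(q^{-1/40}+\frac1{m!}\right).
$$
Since $m!\le e^{m^2}\le q^{1/576}$ and $\theta\le2r_0$, the theorem follows.
\end{proof}

If $\delta$ is fixed and $n,q\to\infty$, the same estimates give $B_k\to1/(k!\,\delta^k)$ for every $k$. The Poisson law stated in the introduction follows by the method of moments.

\begin{proof}[Proof of Theorem~\ref{thm2}]
The mean of $w_z$ is $1$, so $M_1=1$. The other assertions about $M_k$ are contained in Lemma~\ref{lem:sing}. Fix $q$ and $g$, and let $n\to\infty$. By~\eqref{eq:B} and Lemma~\ref{lem:sing},
$$
B_k\longrightarrow\frac{M_k}{k!\,\delta^k}\qquad(1\le k\le m).
$$
So every limit point of $r(n,g,q)$ lies between the two stated partial sums.

For $t\ge0$, the number $1-e^{-t}$ lies between any two consecutive partial sums of its Taylor series. Take $t=w_z(f)/\delta$, average over $f$, and let $z\to\infty$. This places $\rho(g)$ in the same interval, whose length is $M_m/(m!\,\delta^m)\ll\delta^{1/4-m}/m!$.
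\end{proof}

To justify the inequality in~\eqref{eq:second}, note that for $z\ge\delta$ the function $w_z$ is supported on the classes coprime to $g$. These form a proportion $1/\Theta(g)$ of all classes. As $w_z$ has mean $1$, the Cauchy--Schwarz inequality gives $M_2\ge\Theta(g)$.

\subsection{Arbitrary polynomials}
We now prove Theorem~\ref{thm3}. Fix a leading coefficient $\alpha\in\F_q^\times$, and write $f=\alpha f_1$ with $f_1$ monic. For $0\le l<K$, the polynomial $f-g^l$ is irreducible exactly when $f_1-\alpha^{-1}g^l$ is. Multiplying all the shifts by a non-zero constant does not change $\fS$. So~\eqref{eq:B}, and with it both proofs above, are valid for each $\alpha$, and we may average over $\alpha$.

The only other exponent that can occur is $l=n/\delta$, when $\delta\mid n$. It accounts for at most $(q-1)I_q(n)$ further polynomials. By~\eqref{eq:PNT}, their proportion is at most $1/n$. \qed

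\begin{thebibliography}{99}

\bibitem{BS} L. Bary-Soroker, \emph{Hardy--Littlewood tuple conjecture over large finite fields}, Int. Math. Res. Not. (2014), 568--575.

\bibitem{BBD} A. A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982), 5--171.

\bibitem{Carmon} D. Carmon, \emph{The autocorrelation of the M\"obius function and Chowla's conjecture for the rational function field in characteristic 2}, Philos. Trans. Roy. Soc. A \textbf{373} (2015), 20140311.

\bibitem{DDDR} G. M. Del Corso, I. Del Corso, R. Dvornicich and F. Romani, \emph{On computing the density of integers of the form $2^n+p$}, Math. Comp. \textbf{89} (2020), 2365--2386.

\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{ES} C. Elsholtz and J.-C. Schlage-Puchta, \emph{On Romanov's constant}, Math. Z. \textbf{288} (2018), 713--724.

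\bibitem{Gallagher} P. X. Gallagher, \emph{On the distribution of primes in short intervals}, Mathematika \textbf{23} (1976), 4--9.

\bibitem{GWX} H. Gou, V. Y. Wang and M. W. Xu, \emph{Landau's problems through ratios of $L$-functions}, preprint (2026), arXiv:2611.18825.

\bibitem{Illusie} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque \textbf{223} (1994), 9--57.

\bibitem{Katz} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem{MRS} M. R. Murty, M. Rosen and J. H. Silverman, \emph{Variations on a theme of Romanoff}, Internat. J. Math. \textbf{7} (1996), 373--391.

\bibitem{Romani} F. Romani, \emph{Computations concerning primes and powers of two}, Calcolo \textbf{20} (1983), 319--336.

\bibitem{Romanoff} N. P. Romanoff, \emph{\"Uber einige S\"atze der additiven Zahlentheorie}, Math. Ann. \textbf{109} (1934), 668--678.

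\bibitem{Sawin} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. \textbf{170} (2021), 997--1026.

\bibitem{SS} W. Sawin and M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\F_q[T]$}, Ann. of Math. \textbf{196} (2022), 457--506.

\bibitem{SW} I. E. Shparlinski and A. J. Weingartner, \emph{An explicit polynomial analogue of Romanoff's theorem}, Finite Fields Appl. \textbf{44} (2017), 22--33.

\bibitem{Wang} E. Wang, \emph{Romanoff type theorems for polynomials over finite fields}, preprint (2026), arXiv:2609.22875.

\end{thebibliography}

\end{document}
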